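# The Kazhdan constants of $\mathrm{SL}_n(\mathbb Z)$ and $\mathrm{SAut}(F_n)$ in large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Kazhdan constant of $\mathrm{SL}_n(\mathbb Z)$, with respect to the elementary matrices, for every $n\ge 10^6$. Its square is $2\beta_n/(n(n-1))$, where $\beta_n=n-3+O(1/n)$ is the spectral gap of the birth-and-death process on $\{1,\dots,n\}$ with birth rate $k(n-k)$ and death rate $k(k-1)$. We also prove that the Kazhdan constant of $\mathrm{SAut}(F_n)$, with respect to the Nielsen generators, is asymptotic to $\sqrt{2/n}$. This gives the optimal asymptotic lower bound on the spectral gap of the product replacement algorithm. The main difficulty is that all unitary representations must be treated at once. We split the eigenvectors of the Laplacian into pieces that correspond to the two equilibria of the birth-and-death process, and we estimate each piece separately.

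## 1. Introduction, heuristics, and main results

### 1.1 The context

Let $\Gamma$ be a group generated by a finite symmetric set $S$. Its Kazhdan constant is
$$\kappa=\inf_{\pi,f}\ \max_{s\in S}\|\pi(s)f-f\|,$$
where $\pi$ ranges over the unitary representations without nonzero invariant vectors and $f$ over the unit vectors. It is positive exactly when $\Gamma$ has property (T). We consider two families.

- The group $\mathrm{SL}_n(\mathbb Z)$, with the $2n(n-1)$ elementary matrices $e_{ij}^{\pm1}$. The matrix $e_{ij}$ acts on column vectors by $x_i\mapsto x_i+x_j$.
- The group $\mathrm{SAut}(F_n)$, of index two in the automorphism group of the free group on $x_1,\dots,x_n$, with the $4n(n-1)$ Nielsen maps $x_i\mapsto x_ix_j^{\pm1}$ and $x_i\mapsto x_j^{\pm1}x_i$.

We write $\kappa_n^{\rm SL}$ and $\kappa_n^{\rm Aut}$ for their Kazhdan constants.

The problem of computing the Kazhdan constants of $\mathrm{SL}_n(\mathbb Z)$ goes back to Serre (see [HV]). Burger [Bu] obtained partial results for $n=3$. Shalom [Sh] proved a lower bound of order $n^{-2}$ and recorded Żuk's upper bound $\sqrt{2/n}$. Kassabov [Ka] found the correct order, with the lower bound $(42\sqrt n+860)^{-1}$. The best bounds known to us for large $n$ are
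$$\sqrt{\frac{n-2}{2n(n-1)}}\le\kappa_n^{\rm SL}\le\sqrt{\frac2n}\qquad(n\ge6).\tag{1.1}$$
The lower one is due to Kaluba, Kielak and Nowak [KKN], who use Ozawa's sum-of-squares method [Oz]. Following [KNO], they also proved property (T) for $\mathrm{SAut}(F_n)$, $n\ge6$, with a lower bound of order $n^{-1/2}$.

In both families the known upper and lower bounds differ by a constant factor. Here we remove this factor, and for $\mathrm{SL}_n(\mathbb Z)$ we obtain the exact value in large rank.

### 1.2 Notations

All representations are unitary, and we write $g$ for $\pi(g)$. The Laplacian is $\Delta=\sum_{s\in S}(1-s)$, so that
$$\langle f,\Delta f\rangle=\frac12\sum_{s\in S}\|sf-f\|^2 .$$
The infimum of its spectrum over the representations without invariant vectors is denoted by $\lambda_n^{\rm SL}$ or $\lambda_n^{\rm Aut}$. We drop the superscript when the family is clear. The elements of $[n]=\{1,\dots,n\}$ are called *sites*, and $\epsilon_1,\dots,\epsilon_n$ is the standard basis of $\mathbb Z^n$.

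The action of $\mathrm{SL}_n(\mathbb Z)$ on $\Omega=\mathbb F_2^n\setminus\{0\}$ is 2-transitive. Hence $\ell^2(\Omega)=1\oplus\sigma$ with $\sigma$ irreducible. We call a representation of $\mathrm{SL}_n(\mathbb Z)$ *generic* if it contains neither $1$ nor $\sigma$.

### 1.3 Heuristics

On functions of the Hamming weight $k$ of $x\in\Omega$, the operator $-\Delta/2$ generates the birth-and-death process on $\{1,\dots,n\}$ with rates
$$k\to k+1:\ k(n-k),\qquad k\to k-1:\ k(k-1).\tag{1.2}$$
The walk on $\Omega$ has been studied in [CG, BP]. Let $\beta_n$ be the spectral gap of (1.2).

After time is slowed down by a factor $n$, this is a logistic process with $b(x)=x(1-x)$ and $d(x)=x^2$. It has a repulsive equilibrium at $0$ and an attractive one at $1/2$. For a class of such processes, Chazottes, Collet and Méléard [CCM] showed that the limiting spectrum superposes two local spectra: that of a branching process near $0$, and that of an Ornstein–Uhlenbeck process near the attractive point. (See [Zh] for three equilibria.) Their proof splits the eigenvectors between the two regions and compares them with quasi-eigenvectors. Our rates do not satisfy their hypotheses, but both local gaps equal $1$, which suggests $\beta_n\sim n$.

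We transfer their splitting to arbitrary representations, where there is no state space to cut into regions. On $\Omega$, the slow modes at the two equilibria are approximately $\mathbf 1_{\{x=\epsilon_i\}}$ and $(-1)^{x_i}$. The first is fixed by the stabilizer of $\epsilon_i$, and the second by the transposed subgroup. The fixed spaces of these two subgroups exist in every representation, and they will replace the two regions.

A mode located at $\epsilon_i$ escapes to the vectors $\epsilon_i\pm\epsilon_j$ at total rate $2(n-1)$. Returns to weight one lower its energy to about $2n-4$. Modulo 2 the return rate doubles, and the energy drops to about $2n-6$. One therefore expects $\sigma$ to be the extremal representation.

### 1.4 Main results

**Theorem 1.1.** *For every $n\ge10^6$,*
$$\lambda_n^{\rm SL}=2\beta_n\qquad\text{and}\qquad\kappa_n^{\rm SL}=\sqrt{\frac{2\beta_n}{n(n-1)}}=\sqrt{\frac2n}\,\Big(1-\frac1n+O(n^{-2})\Big).$$
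*The value $2\beta_n=2n-6+O(1/n)$ is an eigenvalue of $\Delta$ in $\sigma$, whereas $\Delta\ge2n-5$ in every generic representation.*

**Theorem 1.2.** *As $n\to\infty$, we have $\lambda_n^{\rm Aut}\sim4n$ and $\kappa_n^{\rm Aut}\sim\sqrt{2/n}$.*

The threshold $10^6$ has not been optimized. We do not determine $\kappa_n^{\rm SL}$ below it, nor the exact value of $\kappa_n^{\rm Aut}$.

### 1.5 Consequences on relaxation times

The product replacement walk on $G^n$, for a finite group $G$, applies a uniformly chosen Nielsen map at each step. As observed by Lubotzky and Pak [LP], its gap on any orbit is controlled by $\mathrm{SAut}(F_n)$.

**Corollary 1.3.**

1. *On every orbit with more than one point, the spectral gap of the product replacement walk on $G^n$ is at least $(1-o(1))/n$, uniformly in $G$. The constant $1$ is optimal.*
2. *If $n\ge10^6$ and $G$ is abelian, this gap is at least $\beta_n/(n(n-1))$, with equality for $G=\mathbb Z/2$.*
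3. *If $n\ge10^6$ and $N$ is even, the walk on $\mathrm{SL}_n(\mathbb Z/N)$ by uniformly chosen $e_{ij}^{\pm1}$ has spectral gap exactly $\beta_n/(n(n-1))$.*

*Proof.* Apply the theorems to $\Delta/|S|$ acting on the functions of mean zero on the orbit. For abelian $G$ the action factors through $\mathrm{SL}_n(\mathbb Z)$. The representation $\sigma$ occurs for $G=\mathbb Z/2$, and in $\ell^2(\mathrm{SL}_n(\mathbb Z/N))$ for even $N$. ∎

### 1.6 Organization of the paper

Section 2 states the known bounds that we use. Section 3 reduces the main theorems to three statements. Two of them concern low-energy eigenvectors and are proved in Sections 4 and 5. The third concerns $\sigma$ and is proved in Section 6. The appendix contains three elementary lemmas.

## 2. Standing conventions and known bounds

Let $W$ be the group of signed permutations of the basis. In each family it acts on $\Gamma$ by conjugation, and it permutes $S$ transitively. This gives the following standard identity.

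**Lemma 2.1.** *In both families, $\kappa_n^2=2\lambda_n/|S|$.*

*Proof.* A maximum is at least a mean, which gives "$\ge$". Conversely, given $\pi$ and a unit vector $f$, consider $|W|^{-1/2}(f,\dots,f)$ in $\bigoplus_{w\in W}\pi(w\,\cdot\,w^{-1})$. Its squared displacement under each generator is $2\langle f,\Delta f\rangle/|S|$. ∎

We use (1.1) and the result of [KKN] on $\mathrm{SAut}(F_n)$ in the following form. There is $c_0>0$ such that, for $n\ge6$,
$$\frac{n-2}2\le\lambda_n^{\rm SL}\le2(n-1),\qquad\lambda_n^{\rm Aut}\ge c_0n.\tag{2.1}$$
In particular $\kappa_n^{\rm SL}\ge1/(2\sqrt n)$. Each $e_{ij}^{\pm1}$ is the image of exactly two Nielsen maps, so
$$\lambda_n^{\rm Aut}\le2\lambda_n^{\rm SL}\le4(n-1).\tag{2.2}$$

The bounds of [KKN] are computer-assisted. With Kassabov's bound in their place, our proof gives Theorem 1.1 with a larger threshold and without any computer input.

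## 3. Proof of Theorems 1.1 and 1.2

### 3.1 Some useful operators

Each generator involves two sites. For $I\subset[n]$, let $G_I$ be the subgroup generated by the generators with both sites in $I$, and let $\Delta_I$ be its Laplacian. The group $G_I$ is the member of rank $|I|$ of the same family.

Let $Q_i$ be the orthogonal projection onto the vectors fixed by $G_{[n]\setminus i}$. The *one-site mass* of $f$ is
$$m(f)=\sum_{i=1}^n\|Q_if\|^2 .$$

**Lemma 3.1.** *If $\Delta f=\lambda f$ and $\|f\|=1$, then $(n-2)\lambda\ge(n-m(f))\,\lambda_{n-1}$.*

*Proof.* We have $(n-2)\Delta=\sum_i\Delta_{[n]\setminus i}$ and $\Delta_{[n]\setminus i}\ge\lambda_{n-1}(1-Q_i)$. ∎

This recursion comes from the study of Kac's walk [CCL, Ma], and was applied to random quantum circuits in [HH]. The focus on one-site excitations is close to the mean-field computation of [BV]. Our task is to show that an eigenvector of too low an energy has small one-site mass. The recursion then forces $\lambda_n/(n-1)$ to grow.

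### 3.2 Steps of the proof

We rely on three theorems whose proofs are postponed.

**Theorem 3.2.** *For $n\ge10^5$, the smallest eigenvalue of $\Delta$ in $\sigma$ is $2\beta_n$, and*
$$n-3-\frac{500}n\le\beta_n\le n-3+\frac{28}n .$$

**Theorem 3.3.** *Let $n\ge10^5$. In a generic representation of $\mathrm{SL}_n(\mathbb Z)$, every unit eigenvector $f$ of $\Delta$ with eigenvalue at most $2n-5$ satisfies $m(f)\le1/4$.*

**Theorem 3.4.** *Let $\delta>0$ and let $n$ be large enough, depending only on $\delta$. In a representation of $\mathrm{SAut}(F_n)$ without invariant vectors, every unit eigenvector $f$ of $\Delta$ with eigenvalue at most $(4-\delta)n$ satisfies $m(f)\le1/4$.*

**Proof of Theorem 1.1.** Let $n>10^5$, and let $\theta_n$ be the infimum of the spectrum of $\Delta$ over generic representations. A representation without invariant vectors is the sum of a multiple of $\sigma$ and a generic representation. Hence $\lambda_n=\min\{2\beta_n,\theta_n\}$.

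By Lemma A.2, $\theta_n$ is an eigenvalue in some generic representation. Theorem 3.3 and Lemma 3.1 give
$$\theta_n\ge\min\Big\{2n-5,\ \frac{n-1/4}{n-2}\,\lambda_{n-1}\Big\}.\tag{3.1}$$

Put $g_n=\lambda_n/(n-1)\le2$. If $\lambda_n\ne2\beta_n$, then $\lambda_n=\theta_n<2\beta_n<2n-5$. In that case (3.1) yields
$$g_n\ge g_{n-1}\Big(1+\frac3{4(n-1)}\Big)\ge g_{n-1}\Big(\frac n{n-1}\Big)^{3/4}.\tag{3.2}$$
By (2.1), $g_{10^5}\ge0.49$, and $0.49\cdot9^{3/4}>2$. So (3.2) cannot hold for all $n\in(10^5,9\cdot10^5]$. Thus $\lambda_n=2\beta_n$ for some $n$ in this interval.

This equality propagates. If $\lambda_{n-1}=2\beta_{n-1}$, then $\lambda_{n-1}\ge2n-8.01$, and
$$\frac{n-1/4}{n-2}\,\lambda_{n-1}=\lambda_{n-1}+\frac74\,\frac{\lambda_{n-1}}{n-2}\ge2n-8.01+3.49>2n-5 .$$
By (3.1), $\theta_n\ge2n-5$, and therefore $\lambda_n=2\beta_n$. Induction and Lemma 2.1 complete the proof. ∎

**Proof of Theorem 1.2.** Fix $\delta>0$ and put $g_n=\lambda_n^{\rm Aut}/(n-1)>0$. By Lemma A.2, Theorem 3.4 and Lemma 3.1, for each large $n$ either $g_n\ge4-\delta$ or (3.2) holds.

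By (2.2), the inequality (3.2) cannot hold for all large $n$. Once $g_{n-1}\ge4-\delta$, both alternatives give $g_n\ge4-\delta$. Hence $g_n\to4$, and we conclude with Lemma 2.1. ∎

## 4. Properties of the eigenvectors

In this section $\Gamma=\mathrm{SL}_n(\mathbb Z)$, $n\ge10^5$ and $\eta=2^{3-n/2}$. Consider the abelian subgroups
$$U_i=\langle e_{ij}:j\ne i\rangle,\qquad V_i=\langle e_{ji}:j\ne i\rangle ,$$
and let $p_i$ and $q_i$ be the projections onto their fixed vectors. Both subgroups are normalized by $G_{[n]\setminus i}$, so $p_i$ and $q_i$ commute with $Q_i$.

The pieces of our splitting are the projections
$$R_i=p_iQ_i,\qquad R_i'=q_iQ_i,$$
and the projection $T_i$ onto $\operatorname{Ran}Q_i\cap\ker p_i\cap\ker q_i$.

For a primitive $x\in\mathbb Z^n$, let $R_x$ be the projection onto the vectors fixed by the stabilizer of $x$. The stabilizer of $\epsilon_i$ is $G_{[n]\setminus i}\ltimes U_i$, so $R_{\pm\epsilon_i}=R_i$.

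The automorphism $\vartheta(g)=(g^{\mathsf T})^{-1}$ preserves $S$ and each $G_I$, and it exchanges $U_i$ and $V_i$. Since $g$ and $\vartheta(g)$ fix equally many points of $\Omega$, we have $\sigma\circ\vartheta\simeq\sigma$. Thus $\pi\circ\vartheta$ is generic whenever $\pi$ is.

We begin with two lemmas. The first is in the spirit of Burger's use of invariant measures on tori [Bu].

**Lemma 4.1.** *Let $B=[n]\setminus i$. For $x\in\mathbb Z^B$, define $u(x)$ by one of the formulas $\prod_je_{ij}^{x_j}$, $\prod_je_{ji}^{x_j}$ or $\prod_je_{ji}^{2x_j}$. For $B'\subset B$, let $p^{B'}$ be the projection onto the vectors fixed by $u(\mathbb Z^{B'})$. Then:*

1. *$\|Q_iu(x)Q_i-p^BQ_i\|\le\eta^2$ for every primitive $x$;*
2. *$\|(p^{B'}-p^B)Q_i\|\le\eta$ whenever $|B'|\ge n-3$.*

*Proof.* Conjugation by $G_B$ permutes the $u(x)$ with $x$ primitive transitively. Hence $Q_iu(x)Q_i$ is the same operator $A$ for all these $x$.

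Let $b=|B'|\ge n-3$. By the mean ergodic theorem, $p^{B'}$ is the strong limit of the averages of $u(x)$ over large cubes of $\mathbb Z^{B'}$. Primitive vectors have density $1/\zeta(b)$, so
$$\|Q_ip^{B'}Q_i-A\|\le2\big(1-1/\zeta(b)\big)\le2^{2-b}.$$
Taking $B'=B$ proves (1), since $p^B$ commutes with $Q_i$. For (2), note that $p^{B'}-p^B$ is a projection. The square of the norm in (2) is therefore
$$\|Q_i(p^{B'}-p^B)Q_i\|\le2^{5-n}+2^{3-n}\le\eta^2 .\qquad∎$$

The next lemma is the only place where $\sigma$ is singled out.

**Lemma 4.2.** *Let $\pi$ be generic. Then $\|R_i'R_i\|\le n^{-4}$. Moreover, $\|R_xR_y\|\le n^{-4}$ whenever $x,y$ are primitive and the greatest common divisor of the $2\times2$ minors of $(x,y)$ is $1$ or $2$.*

*Proof.* Let $\tilde q$ be the projection onto the vectors fixed by all $e_{j1}^2$, $j\ne1$. We first prove that
$$\|\tilde qR_1\|\le10\,\eta\sqrt n .\tag{4.1}$$
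Let $v\in\operatorname{Ran}R_1$ be a unit vector, and put $w=\tilde qv\in\operatorname{Ran}Q_1$.

*Step 1: $w$ is close to $\operatorname{Ran}R_1$.* Let $h=I+z\epsilon_1^{\mathsf T}$, where $z\in2\mathbb Z^n$ is supported in $\{3,\dots,n\}$. Then
$$h^{-1}e_{12}h=I+(\epsilon_1-z)\epsilon_2^{\mathsf T}.$$
This matrix fixes $\epsilon_1$, so $e_{12}hv=hv$. Averaging over $z$, we see that the projection of $v$ onto the vectors fixed by all such $h$ is fixed by $e_{12}$. By Lemma 4.1(2), this projection is within $\eta$ of $w$. Hence $\|e_{12}w-w\|\le2\eta$.

Lemma 4.1(1) now gives
$$\|w-p_1w\|^2=\|w\|^2-\langle w,p_1w\rangle\le\tfrac12\|e_{12}w-w\|^2+\eta^2\le3\eta^2 .$$
Put $v'=p_1w\in\operatorname{Ran}R_1$. Since $e_{21}^2w=w$, we obtain
$$\|v'-w\|\le2\eta,\qquad\|e_{21}^2v'-v'\|\le4\eta .$$

*Step 2: an almost invariant vector.* For $x=g\epsilon_1$, put $v'_x=gv'$. This does not depend on the choice of $g$. In $\ell^2(\Omega)\otimes\pi$, define
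$$\Xi=(2^n-1)^{-1/2}\sum_{x\in\{0,1\}^n\setminus\{0\}}\delta_{x\bmod2}\otimes v'_x .$$
Then $\|\Xi\|=\|v'\|$.

Fix $i\ne j$, and let $x'$ be the $0/1$ vector congruent to $e_{ij}x$ modulo 2. Either $e_{ij}x=x'$, or $e_{ij}x=x'+2\epsilon_i$ with $x'_i=0$ and $x'_j=1$. In the second case some $g\in\Gamma$ maps $(\epsilon_1,\epsilon_2)$ to $(x',\epsilon_i)$, and
$$\|v'_{e_{ij}x}-v'_{x'}\|=\|e_{21}^2v'-v'\|\le4\eta .$$
Therefore $\|s\Xi-\Xi\|\le4\eta$ for all $s\in S$.

Because $\pi$ is generic, $\ell^2(\Omega)\otimes\pi$ has no invariant vector. Hence $\|v'\|\le4\eta/\kappa_n\le8\eta\sqrt n$, and (4.1) follows.

*Step 3: conclusion.* We have $R_1'\le q_1\le\tilde q$, so (4.1) gives the first assertion for $i=1$. The other sites follow by conjugation.

For the second assertion, let $d\in\{1,2\}$ be the greatest common divisor. Acting by $\Gamma$, we may assume $x=\epsilon_1$. Acting by $G_{[n]\setminus1}$, we may assume $y=a\epsilon_1+d\epsilon_2$, with $a$ prime to $d$. Acting by $U_1$, we may assume $a=1$. By Lemma 4.1(1),
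$$\|R_xR_y\|=\|R_1e_{21}^dR_1\|\le\|\tilde qR_1\|+\eta^2\le n^{-4}.\qquad∎$$

We now estimate the pieces. In the next two propositions, $\pi$ is generic, $\|f\|=1$, and $\Delta f=\lambda f$ with $\lambda\le2n-5$.

**Proposition 4.3.** *We have $\sum_i\|R_if\|^2\le3600/n$ and $\sum_i\|R_i'f\|^2\le3600/n$.*

*Proof.* The second bound is the first one applied to $\pi\circ\vartheta$.

For $x=g\epsilon_1$, put $F(x)=R_1g^{-1}f$. This is well defined, and $\|F(x)\|=\|R_xf\|$. The eigenvalue equation gives
$$(|S|-\lambda)F(x)=\sum_{s\in S}F(sx).$$
Define the $W$-invariant function
$$\varphi(x)=\Big(\frac1{|W|}\sum_{w\in W}\|F(wx)\|^2\Big)^{1/2}.$$
Since $W$ normalizes $S$, Minkowski's inequality gives
$$(|S|-\lambda)\varphi(x)\le\sum_{s\in S}\varphi(sx).\tag{4.2}$$

We index the values of $\varphi$ by the nonzero entries of $x$; for example, $\varphi_{21}=\varphi(2\epsilon_1+\epsilon_2)$. The vector $\epsilon_1+\dots+\epsilon_k$ is moved by $2k(n-1)$ generators. Of these, $2k(n-k)$ create an entry $\pm1$, another $k(k-1)$ delete an entry, and the last $k(k-1)$ change an entry into $2$. For $k=1,2,3$, the inequality (4.2) and the bound $\lambda\le2n-5$ yield
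$$\begin{aligned}3\,\varphi_1&\le2(n-1)\varphi_{11},\\(2n+1)\,\varphi_{11}&\le2\varphi_1+2\varphi_{21}+4(n-2)\varphi_{111},\\(4n-1)\,\varphi_{111}&\le6\varphi_{11}+6\varphi_{211}+6(n-3)\varphi_{1111}.\end{aligned}\tag{4.3}$$

Let $x$ be one of the vectors occurring in (4.3), and let $k\le4$ be the size of its support. For each $k$-subset $I\subset[n]$, choose $x_I\in Wx$ with support $I$. If $I\ne J$, take $i\in I\setminus J$, and take $j\in J$ with $(x_J)_j=\pm1$. The minor of $(x_I,x_J)$ on rows $i,j$ equals $\pm(x_I)_i\in\{\pm1,\pm2\}$.

Thus Lemmas 4.2 and A.1 apply to the family $(wx_I)_I$, for each $w\in W$. They give $\sum_I\|R_{wx_I}f\|^2\le2$. Averaging over $w$, we get $\varphi(x)^2\le2/\binom nk$. In particular,
$$\varphi_{11},\ \varphi_{21}\le\frac{2.01}n,\qquad\varphi_{211}\le\frac{0.02}n,\qquad\varphi_{1111}\le\frac7{n^2}.$$

The third line of (4.3) now gives $4(n-2)\varphi_{111}\le55/n$. The first two lines then give $3\varphi_1\le2\varphi_1+60/n$. Hence
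$$\sum_i\|R_if\|^2=n\varphi_1^2\le3600/n .\qquad∎$$

**Proposition 4.4.** *We have $\sum_i\|T_if\|^2\le12/n$.*

*Proof.* If $s\in S$ does not involve the site $i$, then $T_is=T_i$. The eigenvalue equation therefore gives
$$(4n-4-\lambda)\,T_if=\sum_{j\ne i}T_i\big(e_{ij}+e_{ij}^{-1}+e_{ji}+e_{ji}^{-1}\big)f .\tag{4.4}$$
Put $Z_{ij}=e_{ij}T_i$. We claim that $\|Z_{ij}^*Z_{kl}\|\le\eta$ whenever $\{i,j\}\ne\{k,l\}$.

If $k=i$, then $e_{ij}^{-1}e_{il}$ is a primitive element of $U_i$. The claim follows from Lemma 4.1(1), because $p_iT_i=0$.

If $k\ne i$, then $i\notin\{k,l\}$ or $k\notin\{i,j\}$. Taking adjoints if necessary, assume that $i\notin\{k,l\}$. Let $p'$ be the projection onto the vectors fixed by all $e_{ir}$ with $r\notin\{i,k,l\}$. The range of $Z_{kl}$ is fixed by $G_{[n]\setminus\{k,l\}}$, so $p'Z_{kl}=Z_{kl}$. Since $U_i$ is abelian, Lemma 4.1(2) gives
$$\|p'Z_{ij}\|=\|p'T_i\|=\|(p'-p_i)T_i\|\le\eta .$$
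This proves the claim.

By Lemma A.1,
$$\sum_{i\ne j}\|T_ie_{ij}^{-1}f\|^2\le2+n^2\eta\le3 .$$
The same argument applies with all the $e_{ij}$ inverted, and it applies to $\pi\circ\vartheta$. This covers the four terms in (4.4). Since $4n-4-\lambda\ge2n$, the Cauchy–Schwarz inequality yields
$$2n\Big(\sum_i\|T_if\|^2\Big)^{1/2}\le4\sqrt{3n}.\qquad∎$$

## 5. Proof of Theorems 3.3 and 3.4

### 5.1 Proof of Theorem 3.3

The operator $Q_i-T_i$ is the projection onto the closure of $\operatorname{Ran}R_i+\operatorname{Ran}R_i'$. For $a\in\operatorname{Ran}R_i$ and $a'\in\operatorname{Ran}R_i'$, Lemma 4.2 gives $\|a\|^2+\|a'\|^2\le2\|a+a'\|^2$. Testing $f$ against $a+a'$, we obtain
$$\|(Q_i-T_i)f\|^2\le2\|R_if\|^2+2\|R_i'f\|^2 .$$
Propositions 4.3 and 4.4 then give $m(f)\le14412/n\le1/4$. ∎

### 5.2 Proof of Theorem 3.4

Let $\pi$ be a representation of $\mathrm{SAut}(F_n)$ without invariant vectors. Here $C$ denotes an absolute constant that may change from line to line. We write $X\approx Y$ if $\|X-Y\|=o(1)$. All $o(\cdot)$ terms are uniform in $\pi$ and in the sites involved.

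The *letters* at site $i$ are $x_i^{\pm1}$, and we write $\bar a=a^{-1}$. For letters $a,b$ at distinct sites, let $E_{ab}$ send $a$ to $ab$ and fix the letters at all other sites. These maps are the elements of $S$, and $E_{ab}^{-1}=E_{a\bar b}$.

For $a,b,c$ at distinct sites, $E_{ab}$ commutes with $E_{cb}$. Evaluation on the letters, with products read as compositions, also gives
$$\begin{aligned}E_{ab}E_{ac}&=E_{bc}E_{ab}E_{bc}^{-1},\\E_{ba}E_{ca}&=E_{cb}^{-1}E_{ba}E_{cb},\\E_{ab}E_{ca}&=E_{ca}E_{cb}E_{ab}.\end{aligned}\tag{5.1}$$

The element $w_{ab}=E_{ba}E_{a\bar b}E_{\bar b\bar a}$ is the signed permutation $a\mapsto\bar b$, $b\mapsto a$. If $|I|\ge3$, the signed permutations in $G_I$ therefore act transitively on the ordered pairs of letters at distinct sites of $I$.

**Lemma 5.1.** *Let $|I|\ge6$, and let $P$ be the projection onto the vectors fixed by $G_I$. If $y_j$ is fixed by $G_{I\setminus j}$ for each $j\in I$, then*
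$$\Big\|(1-P)\sum_jy_j\Big\|^2\le C\sum_j\|y_j\|^2 .$$

*Proof.* Put $y=\sum_jy_j$. A generator with sites $k,l\in I$ moves $y$ by at most $2\|y_k\|+2\|y_l\|$. Hence $\langle y,\Delta_Iy\rangle\le32|I|\sum_j\|y_j\|^2$. By (2.1), $\Delta_I\ge c_0|I|(1-P)$. ∎

With $I=[n]$, the lemma and duality give $\sum_iQ_i\le C$. For $v\in\operatorname{Ran}Q_j$, the norm $\|Q_iv\|$ is the same for all $i\ne j$. Consequently,
$$Q_iQ_j\approx0\qquad(i\ne j).\tag{5.2}$$

**Lemma 5.2.** *The operator $D_i=Q_i\Delta Q_i$ satisfies $D_i\ge(4-o(1))\,n\,Q_i$. If $s\in S$ has sites $i$ and $j$, then $Q_jsQ_i\approx0$.*

*Proof.* Write $Q=Q_i$. Let $a$ be a letter at site $i$, and let $b,c$ be letters at two other, distinct sites. The contractions
$$A_a=QE_{ab}Q,\qquad B_a=QE_{ba}Q$$
do not depend on $b$. They satisfy $A_a^*=A_a$ and $B_a^*=B_{\bar a}$.

*Step 1: approximate projections.* Lemma 5.1, with $I=[n]\setminus i$, gives
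$$\frac1{n-1}\sum_{k\ne i}E_{ax_k}Q\approx A_a,\qquad\frac1{n-1}\sum_{k\ne i}E_{x_ka}Q\approx B_a .\tag{5.3}$$
Let $g\in\{E_{ab},E_{ba}\}$ and $h\in\{E_{ac},E_{ca}\}$. The operator $QghQ$ does not depend on $c$. Averaging over $c=x_k$ and using (5.3), we obtain
$$QghQ\approx(QgQ)(QhQ).\tag{5.4}$$
This is a finite-rank form of the Ismagilov–Olshanski multiplicativity of double cosets; see [Ne] for automorphisms of free groups.

By (5.4) and the first two lines of (5.1), $A_a^2\approx A_a$ and $B_a^2\approx B_a$. For $u\in\operatorname{Ran}Q$ and any $g\in\Gamma$,
$$\|g^{\pm1}u-u\|^2=2\operatorname{Re}\langle u,u-QgQu\rangle .\tag{5.5}$$
It follows that
$$E_{ab}A_a\approx A_a,\qquad E_{ba}^{\pm1}B_a\approx B_a .\tag{5.6}$$
In particular $B_a^*B_a\approx B_a$, and so $B_a\approx B_a^*$.

*Step 2: $X=B_aA_a$ is small.* By (5.4), the last line of (5.1), and (5.6),
$$A_aX\approx QE_{ab}E_{ca}A_a=QE_{ca}E_{cb}E_{ab}A_a\approx X .$$
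Also $B_aX\approx X$. By (5.5), $E_{ab}X\approx X$ and $E_{ba}^{\pm1}X\approx X$ for every $b$. Hence $w_{ab}X\approx X$. Since $E_{\bar ac}=w_{ab}E_{\bar bc}w_{ab}^{-1}$, we also have $E_{\bar ac}X\approx X$.

Thus $sX\approx X$ for the $8(n-1)$ generators involving $i$, and $sX=X$ for the others. By (2.1),
$$c_0n\|Xv\|^2\le\langle Xv,\Delta Xv\rangle\le o(n)\|v\|^2 .$$
So $X\approx0$.

*Step 3: conclusion.* By the first two steps, the self-adjoint operator $Y_a=A_a+\frac12(B_a+B_{\bar a})$ satisfies $Y_a^2\approx Y_a$. Hence $Y_a\le(1+o(1))Q$. The first assertion follows from the identity
$$D_i=(n-1)(8Q-2Y_a-2Y_{\bar a}).$$

Now let $b$ be at site $j$. For $k\notin\{i,j\}$, the element $E_{x_ka}$ lies in $G_{[n]\setminus j}$ and commutes with $E_{ba}$. So $Q_jE_{ba}Q=Q_jE_{ba}E_{x_ka}Q$. Averaging over $k$ and using (5.3), (5.6) and (5.2), we get
$$Q_jE_{ba}Q_i\approx Q_jE_{ba}B_a\approx Q_jB_a\approx0 .$$
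Exchanging the two sites and taking adjoints gives $Q_jE_{ab}Q_i\approx0$. ∎

The last lemma shows that $\Delta$ acts on sums of one-site vectors essentially through the $D_i$.

**Lemma 5.3.** *If $v_i\in\operatorname{Ran}Q_i$ and $\sum_i\|v_i\|^2=1$, then $\big\|\sum_i(D_i-\Delta)v_i\big\|=o(n)$.*

*Proof.* Let $S_{ij}$ be the set of the eight generators with sites $i,j$. The vector to be estimated is
$$r=\sum_{i\ne j}r_{ij},\qquad r_{ij}=(1-Q_i)\sum_{s\in S_{ij}}sv_i .$$
Each $r_{ij}$ is fixed by $G_{[n]\setminus\{i,j\}}$. By its definition, Lemma 5.2 and (5.2),
$$\|r_{ij}\|\le8\|v_i\|,\qquad Q_ir_{ij}=0,\qquad\|Q_jr_{ij}\|\le o(1)\|v_i\| .$$

Put $y_k=\sum_jr_{kj}$ and $y_k'=\sum_ir_{ik}$. Lemma 5.1, with $I=[n]\setminus k$, gives
$$\|y_k\|^2\le Cn\|v_k\|^2,\qquad\|(1-Q_k)y_k'\|^2\le C .$$
Moreover $\|Q_ky_k'\|\le o(1)\sum_i\|v_i\|=o(\sqrt n)$. Hence $\sum_k(\|y_k\|^2+\|y_k'\|^2)=o(n^2)$.

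For $s\in S_{kl}$ we have
$$(1-s)r=(1-s)(y_k+y_l+y_k'+y_l'-r_{kl}-r_{lk}).$$
Summing the squared norms over $s\in S$ gives $\langle r,\Delta r\rangle=o(n^3)$. By (2.1), $\|r\|^2=o(n^2)$. ∎

We can now prove Theorem 3.4. Let $\Delta f=\lambda f$ with $\|f\|=1$ and $\lambda\le(4-\delta)n$. We may assume $m=m(f)>0$. Put $v_i=Q_if/\sqrt m$. By Lemma 5.2,
$$\Big\langle f,\sum_i(D_i-\Delta)v_i\Big\rangle=\sqrt m\,\Big(\sum_i\langle v_i,D_iv_i\rangle-\lambda\Big)\ge\sqrt m\,(\delta-o(1))\,n .$$
The left side is $o(n)$ by Lemma 5.3. Hence $m=o(1)$. ∎

## 6. Spectral theory of the walk modulo 2

We prove Theorem 3.2. Let $L=\Delta/2$ act on $\ell^2(\Omega)$. Its kernel consists of the constants. At a point $x$ of weight $k$,
$$(LF)(x)=k(n-1)F(x)-k\sum_{i:\,x_i=0}F(x+\epsilon_i)-(k-1)\sum_{i:\,x_i=1}F(x-\epsilon_i),\tag{6.1}$$
where the last term is absent if $k=1$.

We will apply Lemma A.3 twice, to matrices of size $n-1$. Apart from a few initial values, we take both times
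$$z_k=\Big(k-1-\frac ck\Big)(n-k-1),\qquad c=\frac{60}n .\tag{6.2}$$
We will also use the inequality $1/(1-y)\le1+2y$ for $0\le y\le1/2$.

**Symmetric eigenfunctions.** Suppose that $F$ depends only on the weight. Passing to the differences $g_k=F(k)-F(k+1)$, we see that the nonzero eigenvalues on such functions are those of the matrix
$$(Jg)_k=k(n+1)g_k-(k+1)(n-k-1)g_{k+1}-k(k-1)g_{k-1},\qquad1\le k\le n-1 .$$
Its smallest eigenvalue is $\beta_n$. In the notation of Lemma A.3, $a_k=k(n+1)$ and $t_k=k^2(k-1)(n-k)$.

For $\mu=n-3+y$, the leading $2\times2$ minor of $J-\mu$ is
$$(4-y)(n+5-y)-4(n-2)=28-(n+9)y+y^2 .$$
It is negative at $y=28/n$. Since $J$ is diagonally similar to a symmetric matrix, $\beta_n\le n-3+28/n$.

For the lower bound, put $\mu=n-3-500/n$. Take
$$z_1=4+\frac{500}n,\qquad z_2=100,\qquad z_3=\frac{3n}2,$$
and use (6.2) for $k\ge4$. The conditions of Lemma A.3 for $k\le4$ follow from
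$$\frac{t_2}{z_1}\le n-124,\qquad\frac{t_3}{z_2}\le0.18\,n,\qquad\frac{t_4}{z_3}\le32,\qquad z_4\le3n-29 .$$
For $k\ge5$ we have
$$\frac{t_k}{z_{k-1}}=\frac{k^2(k-1)}{k-2-c/(k-1)}\le k^2+k+2+\frac4{k-2}+\frac{360}n ,$$
while
$$a_k-\mu-z_k=k^2+k+2+\frac{500}n+\frac{c(n-k-1)}k\ge k^2+k+2+\frac{60}k+\frac{428}n .$$
The remaining conditions therefore hold, and $\beta_n\ge n-3-500/n$.

**Other eigenfunctions.** Suppose that $LF=\nu F$ and that $F$ is not symmetric. The operator $L$ commutes with the permutations of the sites. We may therefore assume that $F\ne0$ is antisymmetric under the exchange of sites $1$ and $2$. Then $F(x)=0$ whenever $x_1=x_2$.

Let $h_k$ be the maximum of $|F|$ over the points of weight $k$ with $(x_1,x_2)=(1,0)$. By (6.1), $J'h\le\nu h$, where
$$(J'h)_k=k(n-1)h_k-k(n-1-k)h_{k+1}-(k-1)^2h_{k-1},\qquad1\le k\le n-1 .$$
By the Perron–Frobenius theorem, the smallest eigenvalue of $J'$ has a positive left eigenvector. Pairing with it shows that this eigenvalue is at most $\nu$.

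For $J'$ we have $a_k=k(n-1)$ and $t_k=(k-1)^3(n-k)$. Put $\mu=n-5/2$. Take $z_1=3/2$ and $z_2=n/3$, and use (6.2) for $k\ge3$. The conditions for $k\le3$ follow from
$$\frac{t_2}{z_1}\le\frac{2n}3,\qquad\frac{t_3}{z_2}\le24,\qquad z_3\le2n-27 .$$
For $k\ge4$,
$$\frac{t_k}{z_{k-1}}\le k^2-k+1+\frac1{k-2}+\frac{300}n\le k^2-k+\frac32+\frac{60}k-\frac{75}n\le a_k-\mu-z_k .$$
Hence $\nu\ge n-5/2>\beta_n$. The smallest nonzero eigenvalue of $L$ is therefore $\beta_n$. ∎

## Appendix A. Almost orthogonality, quasi-eigenvectors, and tridiagonal matrices

**Lemma A.1.** *Let $(Z_a)$ be a finite family of bounded operators with $\sum_b\|Z_a^*Z_b\|\le M$ for all $a$. Then $\sum_a\|Z_a^*f\|^2\le M\|f\|^2$.*

*Proof.* For any vectors $y_a$,
$$\Big\|\sum_aZ_ay_a\Big\|^2\le\sum_{a,b}\|Z_a^*Z_b\|\,\|y_a\|\,\|y_b\|\le M\sum_a\|y_a\|^2 .$$
The statement is the same bound for the adjoint map. ∎

**Lemma A.2.** *Let $n\ge6$. In either family, $\lambda_n$ is an eigenvalue of $\Delta$ in some representation without invariant vectors. For $\mathrm{SL}_n(\mathbb Z)$, the infimum $\theta_n$ of the spectrum over generic representations is an eigenvalue in some generic representation.*

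*Proof.* In the direct sum $\pi$ of a minimizing sequence, the infimum belongs to the spectrum. A sequence of unit quasi-eigenvectors then defines an eigenvector in an ultrapower $\pi^\omega$.

Since $\lambda_n>0$, the absence of invariant vectors is equivalent to the inequality $\Delta\ge\lambda_n$, which passes to ultrapowers. For the second statement, apply this remark to $\ell^2(\Omega)\otimes\pi$, whose ultrapower is $\ell^2(\Omega)\otimes\pi^\omega$. ∎

**Lemma A.3.** *Let $J$ be a real $N\times N$ tridiagonal matrix with diagonal entries $a_k$ and with $t_k=J_{k-1,k}J_{k,k-1}>0$. Suppose that $z_1,\dots,z_{N-1}>0$ and $z_N\ge0$ satisfy*
$$z_1\le a_1-\mu,\qquad z_k+\frac{t_k}{z_{k-1}}\le a_k-\mu\quad(2\le k\le N).$$
*Then every eigenvalue of $J$ is at least $\mu$.*

*Proof.* The matrix $J$ is diagonally similar to the symmetric matrix with off-diagonal entries $\sqrt{t_k}$. In the quadratic form of that matrix, use
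$$2\sqrt{t_k}\,|y_{k-1}y_k|\le z_{k-1}y_{k-1}^2+\frac{t_k}{z_{k-1}}\,y_k^2 .\qquad∎$$
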